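# Beating Factor Two for Weighted Flexible Graph Connectivity and Two-Edge-Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-\varepsilon)$-approximation for Flexible Graph Connectivity with arbitrary nonnegative costs, where $\varepsilon>0$ is an absolute constant. The best previous ratio was 2. As a special case, we obtain the first constant ratio below 2 for the minimum-cost 2-edge-connected spanning subgraph problem with arbitrary costs.

## 1. Introduction

An instance of *Flexible Graph Connectivity* (FGC) is an undirected multigraph with rational edge costs $c\ge0$, in which every edge is *safe* or *unsafe*. We seek a cheapest spanning subgraph that is connected and stays connected after the deletion of any one unsafe edge. If all edges are unsafe, this is the minimum-cost 2-edge-connected spanning subgraph problem (2-ECSS).

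**Previous results.** Adjiashvili, Hommelsheim and Mühlenthaler [1] introduced FGC and gave a 2.523-approximation. Boyd, Cheriyan, Haddadan and Ibrahimpur [2] improved the ratio to 2. This matches the best known ratio for weighted 2-ECSS, due to Khuller and Vishkin [11] and also attained by Jain [10].

Ratios below 2 were known only in special cases. These include unit-cost FGC [9], weighted tree augmentation [15, 5] and unit-cost forest augmentation [7]. Most recently, Hommelsheim and Kollenberg [8] obtained $2-1/(5M+3)$ for 2-ECSS with costs in $[1,M]$. They list the case of general costs as open.

**Theorem 1.** *FGC with arbitrary nonnegative costs has a deterministic polynomial-time $(2-\varepsilon)$-approximation algorithm, with $\varepsilon=2^{-4200}$. In particular, so does weighted 2-ECSS.*

The constant $\varepsilon$ is tiny and the exponent of the running time is huge; we have optimized neither. For 2-ECSS with moderate $M$, the ratio in [8] remains numerically better. Our guarantee is relative to the integral optimum, not to an LP relaxation.

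**Approach.** The known 2-approximation consists of a spanning tree $T$ and a set $U$ of edges covering it. In the difficult case both cost about $\mathrm{OPT}$, so exchanging $U$ for an optimal solution only breaks even. However, the exchange also makes every tree edge outside that solution redundant. We therefore use a greedy algorithm that is rewarded both for replacing edges of $U$ and for making edges of $T$ redundant.

The main difficulty is to cut an optimal solution into tractable pieces that keep almost all of the first reward and a constant fraction of the second. The main new ingredient, Theorem 7, does this for the second reward. It fractionally packs certificates of redundancy with constant congestion.

**Ideas from earlier work.** The greedy scheme is Zelikovsky's relative greedy method [17], brought to tree augmentation in [4, 15]. Splitting a directed solution into a tree and a cover appears in [7]. Lemma 12 is the decomposition theorem of Traub and Zenklusen [15], in the form for subtrees due to Ravi, Zhang and Zlatin [12]; we include a proof. Dynamic programming over a laminar family that is not fixed in advance appears in [16]. The colouring step in Lemma 2 is a form of a theorem of Cheriyan, Jordán and Ravi [3].

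**Standard tools.** Besides the minimax theorem, we use the following facts (see [13]).

- If every nonempty vertex set avoiding a root $r$ is entered by at least two arcs, then there are two arc-disjoint spanning $r$-arborescences (Edmonds). A cheapest such pair can be found in polynomial time.
- Every multigraph has a laminar family of vertex sets that contains one side of a minimum $u$–$v$ cut for each pair $u,v$ (Gomory and Hu [6]).
- For the cut function $d$ of a graph, $d(S)+d(X)$ is at least each of $d(S\cap X)+d(S\cup X)$ and $d(S\setminus X)+d(X\setminus S)$.

## 2. The starting solution

Assume that the instance is feasible and loopless. Replace each vertex $v$ by a cycle of $\max\{3,\deg v\}$ unsafe edges of cost zero, and attach the edges at $v$ to distinct vertices of this cycle. Solutions transfer in both directions at equal cost, by adding or contracting the cycles. From now on we work with this instance and call its vertex set $V$.

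Form a multigraph $\widehat G$ with two *copies* of each safe edge and one copy of each unsafe edge. A copy has the cost of its *original*. The copies of a feasible solution form a 2-edge-connected spanning subgraph of $\widehat G$. Conversely, the originals of any such subgraph form a feasible solution. The maximum degree of $\widehat G$ is at most 4, and that of any spanning tree is at most 3.

Bidirect $\widehat G$, fix a root, and compute a cheapest pair of arc-disjoint spanning arborescences, as in [11, 2]. The bidirected copies of an optimal solution contain such a pair, and each arborescence uses each original at most once. So the pair costs at most $2\,\mathrm{OPT}$. Let $T$ be the rooted tree underlying the cheaper arborescence.

The edges of $\widehat G$ outside $T$ are *links*. A link $\ell$ *covers* the edges of the tree path $P_\ell$ between its ends. "Higher" means closer to the root. A path is *vertical* if one end is an ancestor of the other. The *apex* of a subtree is its highest vertex, and the apex of a link $\ell$ is that of $P_\ell$. An edge is *inside* a vertex set if both its ends belong to the set.

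For each arc $(v,w)$ of the second arborescence, consider the vertical path from $w$ to the lowest common ancestor of $v$ and $w$. The subtree below any tree edge $g$ is entered by such an arc. By arc-disjointness this arc comes from a link, and its vertical path contains $g$.

Order these paths by nondecreasing depth of their apexes, and assign each tree edge to the first path containing it. Each path receives a bottom subpath, possibly empty. Discarding the empty ones, we obtain a link set $U$ and vertical paths $Q_u\subseteq P_u$, for $u\in U$, that partition the edges of $T$. Moreover,
$$c(T)\le \mathrm{OPT},\qquad c(T)+c(U)\le2\,\mathrm{OPT}.\tag{1}$$

## 3. The algorithm

A link set $K$ *frees* a tree edge $b$ if every cut of $T+K$ containing $b$ has at least three edges. Adding links preserves this property. Freed edges can be deleted individually, and the next lemma deletes a constant fraction of them together.

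**Lemma 2.** *Let $H$ be a 2-edge-connected multigraph, and let $R$ be a set of edges none of which lies in a cut of size two. In polynomial time one can find $R'\subseteq R$ such that $H-R'$ is 2-edge-connected and $c(R')\ge c(R)/9$.*

*Proof.* Scan $R$ by nonincreasing cost, deleting an edge whenever the graph stays connected. Let $R_1$ be the deleted set. Consider a prefix $P$ of the scan, and let $H-P$ have $j$ components. Exactly $j-1$ edges of $P$ are kept. If $j\ge2$, at least three edges leave each component, so $|P|\ge3j/2$. Thus at least a third of every prefix is deleted, and $c(R_1)\ge c(R)/3$.

Take a rooted spanning tree $T'$ of $H-R_1$. View the other edges as links for $T'$, and order $R_1$ by nondecreasing apex depth. Consider one of the at most two vertical halves of the path of $\ell\in R_1$. As we descend this half, the set of earlier links covering the current edge can only shrink. Hence at most two links occur as the unique earlier link on some edge of the path of $\ell$. Colour $R_1$ greedily with three colours, giving $\ell$ a colour different from those of these links.

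An edge of $T'$ covered only by links of $R_1$ is covered by at least two of them, and the first two have different colours. So deleting any one colour class preserves 2-edge-connectivity. Let $R'$ be the most expensive class. ∎

Give each $u\in U$ the *reward* $\rho(u)=c(u)$, and each $b\in T$ the reward $\rho(b)=c(b)/9$. A link set $K$ collects the items
$$I(K)=\{u\in U: K\text{ covers every edge of }Q_u\}\ \cup\ \{b\in T:K\text{ frees }b\}.$$
The *charge* $\operatorname{ch}(K)$ is a sum over the originals $e$ that have a copy in $K$. Such an $e$ contributes $c(e)/9$ if it also has a copy in $T$, and $c(e)$ otherwise. The charge is monotone and subadditive.

A *carving* is a laminar family on $V$ that contains $V$ and all singletons, and in which every non-singleton member is the disjoint union of two members. The *width* of $K$ is the least $w$ for which some carving satisfies $|\delta_{T+K}(X)|\le w$ for all its members $X$. This is the carving width [14] of $T+K$.

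**Lemma 3.** *Fix $w\ge3$ and a rational $\theta>0$. Given $I\subseteq U\cup T$, one can maximize $\rho(I(K)\setminus I)-(1+\theta)\operatorname{ch}(K)$ over link sets $K$ of width at most $w$ in polynomial time.*

*Proof.* Set the rewards of $I$ to zero. The *boundary* of $X\subseteq V$ in $T+K$ consists of the vertices of $X$ incident with an edge leaving $X$. The *profile* of $X$ maps each 2-colouring of the boundary to the least number of bichromatic edges inside $X$, over all extensions of the colouring to $X$. Values are truncated at 3.

The profiles of two disjoint sets, together with the edges leaving those sets, determine the profile of their union. Also, for $b\in\delta_T(X)$, the profiles of $X$ and $V\setminus X$ together with $\delta_{T+K}(X)$ determine
$$\lambda(b)=\min\{3,\ \text{the size of a smallest cut of }T+K\text{ containing }b\}.$$
The edge $b$ is covered exactly when $\lambda(b)\ge2$, and freed exactly when $\lambda(b)=3$.

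A state of our dynamic program consists of:

- a set $X$ and the links of $K$ leaving it, with $|\delta_{T+K}(X)|\le w$;
- the profile of $X$ and a guess for the profile of $V\setminus X$;
- a bit for each edge of $\delta_T(X)$, saying whether we claim the path $Q_u$ containing that edge.

The set $\delta_T(X)$ determines $X$ up to complementation, so there are polynomially many states. For a singleton $X$, we require incident edges of the same $Q_u$ to have equal bits.

States for disjoint sets $X_1,X_2$ combine into a state for $X=X_1\cup X_2$ under three conditions. First, all three states agree on the choices of links and bits that they share. Second, the profile of $X$ is the one computed from $X_1$ and $X_2$. Third, the guess for $V\setminus X_1$ is the profile computed from the profile of $X_2$ and the guess for $V\setminus X$, and symmetrically for $X_2$.

At this step we account for the edges between $X_1$ and $X_2$. We subtract $1+\theta$ times the charge of the chosen links; parallel copies are handled at the same step. For each tree edge $b$ we add $\rho(b)$ if $\lambda(b)=3$. If its bit is set, we require $\lambda(b)\ge2$, and we add $\rho(u)$ if $b$ is the top edge of $Q_u$.

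For each state we keep the best value, processing states by increasing $|X|$. At $X=V$ the guess is the trivial profile. By downward induction, all guesses in a derivation of this state are correct. Such derivations therefore correspond exactly to a link set with a carving of width at most $w$, together with a choice of fully covered paths $Q_u$. ∎

**The algorithm.** The constants $w$ and $\theta$ are fixed in Section 7.

1. Compute $T$ and $U$, and set $I=\emptyset$.
2. Find a maximizer $K$ as in Lemma 3. If its value is positive, select $K$, add $I(K)$ to $I$, and repeat this step.
3. Let $K^+$ be the union of the selected sets, and let $H=T+K^++(U\setminus I)$. Let $R$ consist of the edges of $T\cap I$ whose originals have no copy in $K^+$. Apply Lemma 2 and output the originals of $H-R'$.

Each selection enlarges $I$, so the running time is polynomial. Every tree edge is covered in $H$, so $H$ is 2-edge-connected. Every edge of $R$ is freed. Hence Lemma 2 applies and the output is feasible.

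Among the originals with a copy in $K^+$, let $E_1$ be those with a copy in $T$, and let $E_0$ be the others. The output costs at most $c(T)-c(R')+c(U\setminus I)+c(E_0)$, and $c(R')\ge(c(T\cap I)-c(E_1))/9$. The selection rule gives
$$c(E_0)+c(E_1)/9=\operatorname{ch}(K^+)\le\rho(I)/(1+\theta).$$
Therefore
$$c(\text{output})\le c(T)+c(U)-\frac{\theta}{1+\theta}\,\rho(I).\tag{2}$$

It remains to show that $\rho(I)=\Omega(\mathrm{OPT})$ whenever $c(T)+c(U)$ is close to $2\,\mathrm{OPT}$. All remaining constructions are used only in the analysis.

## 4. Small cuts and thin link sets

Fix an optimal solution, and let $O$ be the set of all copies of its edges that are not in $T$. The graph $G=T+O$ is 2-edge-connected and has maximum degree at most 4. Write $d(X)=|\delta_G(X)|$, and write $O[X]$ for the set of links of $O$ inside $X$.

Let $B$ be the set of tree edges freed by $O$. It contains every tree edge whose original is not in the optimal solution, because every cut contains two copies of optimal edges.

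Call a nonempty set $X$ *solid* if it has no partition into two nonempty sets $X_1,X_2$ with $d(X_1),d(X_2)<d(X)$. This is a standard well-linkedness condition. A solid set induces a connected subgraph, since otherwise its boundary edges would be divided between two parts that each have positive cut size.

If $S$ splits a solid set $X$, then $d(X\cap S)\ge d(X)$ or $d(X\setminus S)\ge d(X)$. The cut inequalities give
$$\begin{aligned}d(X\cap S)\ge d(X)&\ \Longrightarrow\ d(S\cup X)\le d(S),\\ d(X\setminus S)\ge d(X)&\ \Longrightarrow\ d(S\setminus X)\le d(S).\end{aligned}\tag{3}$$

Fix an inclusion-maximal laminar family $\mathcal L$ of solid sets $X$ with $d(X)\le4$. It contains $V$ and all singletons. The *children* of a non-singleton $Y\in\mathcal L$ are its maximal proper subsets in $\mathcal L$. They partition $Y$.

**Lemma 4.** *Let $Y\in\mathcal L$ be a non-singleton, and let $R\subseteq Y$ satisfy $d(R)\le4$. Then $R$ meets at most 8 children of $Y$, or $Y\setminus R$ meets at most 4.*

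*Proof.* First let $R\ne Y$ be a nonempty union of children. Then $d(R)\ge2$. We show by induction on $d(R)$ that $R$ contains at most $2^{d(R)-2}$ children.

If $R$ contains more than one child, it is not solid, by maximality of $\mathcal L$. Take a partition $R_1,R_2$ with $d(R_1),d(R_2)<d(R)$. If a child $X$ is split, say with $d(X\cap R_1)\ge d(X)$, move all of $X$ to $R_1$. By (3), neither cut size increases. In particular, neither part becomes $R$. We end with two nonempty unions of children, and induction applies.

A general $R$ splits at most four children, since children are connected. By (3), we can add or remove each split child to obtain a union $R'$ of children with $d(R')\le4$. If $R'=Y$, then $Y\setminus R$ meets only split children. Otherwise $R'$ contains at most four children, and $R$ meets at most eight. ∎

For $M\subseteq O$, call a vertex set *$M$-marked* if it contains an end of a link of $M$. Call $b\in B$ *$M$-blocked* if $O\setminus M$ does not free $b$.

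**Lemma 5.** *If a non-singleton $Y\in\mathcal L$ has $m$ children that are $M$-marked, then at most $229(m+1)$ children of $Y$ contain an end of an $M$-blocked edge.*

*Proof.* Let $Z$ be the union of the unmarked children, and write $\delta_Z$ for cuts in $G[Z]$. Call a vertex of $Z$ a *terminal* if it is incident with $\delta_G(Z)$. The number $\tau$ of terminals is at most $4(m+1)$.

The graph $G[Z]$ contains no link of $M$. So every blocked edge inside $Z$ lies in a cut of $G[Z]$ of size at most two. By the Gomory–Hu theorem, there is a laminar family $\mathcal S$ on $Z$ whose cuts $\delta_Z(S)$ have size at most two and together contain all these edges. We may assume that each such cut contains a blocked edge. Each $S\in\mathcal S$ then contains a terminal, since otherwise an edge of $B$ would lie in a cut of $G$ of size at most two.

The members of $\mathcal S$ have at most $2\tau$ distinct intersections with the terminal set. Members with the same intersection form a chain $S_1\subset\dots\subset S_r$. For $i<j$, the set $S_j\setminus S_i$ has no terminal, so $d(S_j\setminus S_i)\le4$.

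Let $i$ be the largest index such that $S_i\setminus S_1$ meets at most eight children. Every edge in $\delta_Z(S_j)$ with $j\le i$ lies inside $S_i\setminus S_1$ or belongs to $\delta_Z(S_1)\cup\delta_Z(S_i)$. The ends of these edges lie in at most $8+8$ children.

If $i<r$, apply Lemma 4 to $S_{i+1}\setminus S_1$. It shows that $S_r\setminus S_{i+1}$ meets at most four children. In the same way, the cuts with $j>i$ account for at most $4+8$ children.

So each chain accounts for at most 28 children. Adding the marked children and those containing terminals gives at most $m+\tau+56\tau\le229(m+1)$. ∎

Call $K\subseteq O$ *$\alpha$-thin* if the following holds for every non-singleton $Y\in\mathcal L$ and every tree edge $g$: the ends of the links of $K\cap O[Y]$ that cover $g$ lie in at most $\alpha$ children of $Y$. Subsets of $\alpha$-thin sets are $\alpha$-thin. A thin set may cover a tree edge arbitrarily often.

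**Lemma 6.** *An $\alpha$-thin set $K$ has width at most $12\alpha+28$.*

*Proof.* The tree $T$ has a carving $\mathcal C$ with $|\delta_T(S)|\le3$ for all $S\in\mathcal C$. To build it, start from each vertex and add its child subtrees one at a time.

The components of the graphs $(T+K)[X]$, for $X\in\mathcal L$, form a laminar family containing $V$ and all singletons. We refine this family to a carving.

Let $Y\in\mathcal L$ be a non-singleton, and let $Y'$ be a component of $(T+K)[Y]$. It is partitioned into *parts*, each a component of $(T+K)[X]$ for some child $X$ of $Y$. Choose a representative vertex in each part. For $S\in\mathcal C$, let $\widehat S$ be the union of the parts whose representatives lie in $S$. The nonempty sets $\widehat S$ form a binary hierarchy from the parts up to $Y'$.

It remains to bound $|\delta_{T+K}(\widehat S)|$. At most four of these edges leave $Y$. Every other edge $e$ of this cut joins two parts in different children of $Y$. Either $e$ crosses $S$, or $S$ splits one of the two parts, which then contains an edge crossing $S$. In both cases, $e$ leaves a child containing an end of an edge of $\delta_{T+K}(S)$ that lies inside $Y$.

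Every link crossing $S$ covers one of the at most three edges of $\delta_T(S)$. So there are at most $6+3\alpha$ such children. At most four edges leave each of them, which gives the bound $4+4(6+3\alpha)$. ∎

## 5. Packing certificates of redundancy

Call a link set *connected* if the union of its tree paths is a subtree. Put
$$\kappa=2^{512},\qquad \alpha_0=2^{14}\kappa,\qquad C=2^{17}\kappa^2.$$

**Theorem 7.** *There are weights $z_\Gamma\in[0,1]$ on the connected $\alpha_0$-thin sets $\Gamma\subseteq O$ such that*
$$\sum_{\Gamma\text{ frees }b}z_\Gamma\ge1\quad(b\in B),\qquad\qquad\sum_{\Gamma\ni\ell}z_\Gamma\le C\quad(\ell\in O).$$

We prove the dual statement. For any prices on $O$, we construct thin sets that together free all of $B$ and whose total price is at most $C$ times the price of $O$.

### 5.1 Canonical witnesses

For $A\subseteq O$, let $N_A(g)$ be the set of links of $A$ covering the tree edge $g$. If $N_A(b)\neq\emptyset$, let $J_A(b)$ be the intersection of the paths of the links in $N_A(b)$. This is a path containing $b$.

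A cut is determined by its tree edges. The cut whose only tree edge is $b$ contains the links $N_A(b)$. The cut whose tree edges are $b$ and $g$ contains the links $N_A(b)\triangle N_A(g)$. So $A$ frees $b$ exactly when $|N_A(b)|\ge2$ and $N_A(g)\ne N_A(b)$ for all $g\ne b$. Equivalently:

**(F)** $A$ frees $b$ if and only if $|N_A(b)|\ge2$ and the links of $A\setminus N_A(b)$ cover $J_A(b)-b$.

Number the links of $O$ as $\ell_1,\dots,\ell_n$ by nondecreasing apex depth, and give $\ell_i$ the weight $2^{n+1}+2^i$. Distinct subsets have distinct weights, and a set of smaller cardinality is lighter. A link with a strictly higher apex is also lighter. If $A$ frees $b$, let the *witness* $W(b,A)$ be the lightest subset of $A$ that frees $b$.

Split $J_A(b)-b$ at the apex of $J_A(b)$. This gives at most three nonempty vertical paths, called *segments*. A link $x$ is *inner* for a segment $\sigma$ if it covers an edge of $\sigma$ but neither the first nor the last edge of $\sigma$. In that case its apex is the top of $P_x\cap\sigma$, which is strictly below the top of $\sigma$. Also,
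$$P_x\cap P=P_x\cap\sigma\quad\text{for every tree path }P\supseteq\sigma.\tag{4}$$
In particular, $x$ does not cover $b$, and it is inner for only one segment.

**Lemma 8.** *Let $W=W(b,A)$.*

*(a) At most nine links of $W$ are not inner for any segment.*

*(b) Let $x_1,\dots,x_r$ be the links of $W$ that are inner for $\sigma$. No interval $P_{x_i}\cap\sigma$ is contained in the union of the others. We can therefore number them so that both ends of these intervals strictly descend.*

*(c) For $i\ge2$, the link $x_{i-1}$ covers the parent edge of the apex of $x_i$. No link of $A\setminus N_A(b)$ covering that edge has a strictly higher apex than $x_{i-1}$.*

*(d) Every tree edge is covered by at most 15 links of $W$.*

*Proof.* We have $J_A(b)\subseteq J_W(b)$. So by (F), the links of $W\setminus N_A(b)$ cover all segments.

(a) Choose two or three links of $N_A(b)$ whose paths intersect in exactly $J_A(b)$. To do so, take any link of $N_A(b)$ and, on each side of $b$, a link of $N_A(b)$ that follows its path for the shortest distance. Add a second link if these all coincide.

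Now add all inner links of $W$. For each end edge of each segment, also add a link of $W\setminus N_A(b)$ that covers this edge and as much of the segment as possible. The resulting set frees $b$ by (F). It has at most nine links besides the inner links of $W$. Since $W$ has minimum cardinality, (a) follows.

For (b) and (c) we use an exchange argument. By (4) and (F), the only role of an inner link $x\in W$ is to cover $P_x\cap\sigma$. Hence that interval cannot be covered by the other links of $W\setminus N_A(b)$, even with the help of one link of $A\setminus N_A(b)$ that is lighter than $x$. This proves (b).

(c) Let $g\in\sigma$ be the parent edge of the apex of $x_i$. If $x_{i-1}$ does not cover $g$, then no $x_j$ does. So $g$ is covered by a link of $W\setminus N_A(b)$ that also covers an end edge of $\sigma$. That link covers the whole interval of $x_{i-1}$ or of $x_i$, a contradiction.

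Next, suppose that $f\in A\setminus N_A(b)$ covers $g$ and has a strictly higher apex than $x_{i-1}$. Then $f$ and $x_i$ together cover the interval of $x_{i-1}$, and $f$ is lighter than $x_{i-1}$. This is again a contradiction.

(d) All inner links for $\sigma$ that cover a given tree edge pass through a vertex of $\sigma$ nearest to that edge. Among three intervals with a common vertex, one lies in the union of the other two. So (b) allows at most two such links per segment. With (a), the total is at most $9+6$. ∎

Next we show that witnesses behave in only boundedly many ways on the far side of a small cut.

Let $d(Z)\le8$, and let $\partial Z$ be the set of vertices of $Z$ incident with $\delta_G(Z)$. The *type* of $F\subseteq O[Z]$ maps each 2-colouring of $\partial Z$ to the least number of bichromatic edges of $(T+F)[Z]$, over all extensions to $Z$. Values are truncated at 3. There are at most $4^{256}=\kappa$ types.

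**Lemma 9.** *Let $d(Z)\le8$.*

*(a) If $b$ is not inside $Z$, then whether $A$ frees $b$ depends only on $A\setminus O[Z]$ and the type of $A\cap O[Z]$.*

*(b) Fix $A$. As $b$ ranges over the edges freed by $A$ that are not inside $Z$, the set $W(b,A)\cap O[Z]$ takes at most $\kappa$ values.*

*Proof.* To find a smallest cut containing $b$, colour $(V\setminus Z)\cup\partial Z$ so that $b$ is bichromatic, and extend the colouring optimally to $Z$. Up to truncation at 3, the cost of the extension is given by the type. This proves (a). By (a), $W(b,A)\cap O[Z]$ is the unique lightest subset of $A\cap O[Z]$ of its type. This proves (b). ∎

### 5.2 The price of long witnesses

In Sections 5.2 and 5.3, fix prices $p(\ell)$, for $\ell\in O$, that are integer powers of two. For each price $t$ that occurs, put
$$A_t=\{\ell\in O:p(\ell)\le t\},\qquad M_t=\{\ell\in O:p(\ell)\ge t\}.$$
For $b\in B$, let $t_b$ be the least price $t$ such that $A_t$ frees $b$. Let $W_b=W(b,A_{t_b})$. Note that $b$ is $M_s$-blocked for every price $s\le t_b$.

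For each segment of $W_b$, divide the sequence $x_1,\dots,x_r$ into maximal runs of strictly decreasing price. The *head* of $W_b$ consists of its non-inner links and the first run of each segment. The other links form the *tail*. By Lemma 8(a), a head contains at most 12 links of any one price.

**Lemma 10.** $\sum_{b\in B}p(\text{tail of }W_b)\le6\,p(O)$.

*Proof.* The price of a run is at most twice the price of its first link. So it suffices to show that a link $x$ starts a tail run for at most three edges $b$.

Let $g$ be the parent edge of the apex of $x$. For each such $b$, let $\sigma_b$ be the segment for which $x$ is inner, and let $y_b$ be the predecessor of $x$ in its sequence. Then $g\in\sigma_b$, and $y_b$ covers $g$. Moreover $p(y_b)\le p(x)$. Hence $y_b\in A_{t_{b'}}$ for every other such edge $b'$.

*Claim. For two such edges $b\neq b'$, either $y_{b'}$ covers $b$ or $y_b$ covers $b'$.*

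The smaller of the sets $A_{t_b},A_{t_{b'}}$ frees one of the two edges. It therefore contains a link $f$ covering exactly one of them, and $f$ belongs to both sets. By symmetry, suppose that $f$ covers $b$ and not $b'$. Then $P_f\supseteq\sigma_b\ni g$.

By Lemma 8(c) for $b'$, the apex of $y_{b'}$ is at least as high as that of $f$. So it is at least as high as the top of $\sigma_b$, and strictly higher than the apex of $y_b$. By Lemma 8(c) for $b$, the link $y_{b'}$ must cover $b$. This proves the claim.

Suppose that there are four such edges. They form six pairs, so by the claim some $y_{b_3}$ covers two others, $b_1$ and $b_2$. Its path then contains both $\sigma_{b_1}$ and $\sigma_{b_2}$. By (4),
$$P_x\cap\sigma_{b_1}=P_x\cap\sigma_{b_2}.$$
By the claim, we may assume that $y_{b_2}$ covers $b_1$. It then covers all of $\sigma_{b_1}$, and hence all of $P_x\cap\sigma_{b_2}$. This contradicts Lemma 8(b) for $b_2$. ∎

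### 5.3 Grouping witnesses

Many heads may contain the same expensive link. We group the witnesses so that they share such links.

Let $M\subseteq O$ be nonempty. Call an $M$-marked non-singleton member of $\mathcal L$ *unary* if it has exactly one marked child, and *branching* otherwise. The *$M$-cells* are the following sets:

1. the marked singletons;
2. the unmarked children of branching sets;
3. the sets $Y_1\setminus X$, where $Y_1\supset\dots\supset Y_r$ is a maximal parent–child chain of unary sets and $X$ is the marked child of $Y_r$.

The cells partition $V$, as one sees by considering the smallest marked member of $\mathcal L$ containing a given vertex. Every cell $D$ has $d(D)\le8$. Cells of kinds 2 and 3 are unmarked. We need three further properties.

**(C1)** *If $M\subseteq M'$, then every $M'$-cell lies in an $M$-cell.*

Every singleton, and every member of $\mathcal L$ that is not $M$-marked, lies in one $M$-cell. This settles kinds 1 and 2. For kind 3, if $X$ is not $M$-marked, then neither is $Y_1$. If $X$ is $M$-marked, then all the $Y_i$ are also unary for $M$.

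**(C2)** *At most $1380|M|$ cells contain an end of an $M$-blocked edge.*

The marked members of $\mathcal L$ form a tree with at most $2|M|$ leaves. So there are at most $2|M|$ cells of kind 1 and at most $4|M|$ of kind 3. Let $m_Y$ be the number of marked children of a branching set $Y$. Then $\sum_Y(m_Y+1)\le3\sum_Y(m_Y-1)\le6|M|$. By Lemma 5, at most $1374|M|$ cells of kind 2 contain an end of a blocked edge.

**(C3)** *For each cell $D$ and each non-singleton $Y\in\mathcal L$, at most 458 children of $Y$ contain a vertex of $D$ that is an end of an $M$-blocked edge.*

If $Y$ is branching, then $D$ meets at most one child of $Y$. Otherwise, apply Lemma 5 with $m\le1$.

Let $v_b$ be the lower end of the tree edge $b$. For each price $t$ and each $M_t$-cell $D$, define the *group*
$$\Gamma(t,D)=\bigcup\{W_b:\ b\in B,\ t_b=t,\ v_b\in D\}.$$
Every edge of $B$ is freed by its group.

**Lemma 11.** *Every group is $\alpha_0$-thin, and $\sum_{t,D}p(\Gamma(t,D))\le (C/2)\,p(O)$.*

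*Proof. Thinness.* Fix a group $\Gamma(t,D)$, a non-singleton $Y\in\mathcal L$, and a tree edge $g$. All witnesses in the group are defined from the same set $A_t$. Consider their links that lie inside $Y$ and cover $g$.

By Lemmas 9(b) and 8(d), the edges $b$ with $v_b\notin Y$ contribute at most $15\kappa$ such links in total.

By (C3), the remaining vertices $v_b$ lie in at most 458 children of $Y$. Fix one such child $X$. Apply the same two lemmas with $Z=V\setminus X$. The edges $b$ with $v_b\in X$ contribute at most $15\kappa$ links that have no end in $X$. Links with an end in $X$ meet only $X$ and at most four other children.

So the total number of children met is at most $30\kappa\cdot459+5\cdot458\le\alpha_0$.

*Price.* Fix a price $s$. Call two edges $b,b'\in B$ with $t_b,t_{b'}\ge s$ *equivalent* if:

- $v_b$ and $v_{b'}$ lie in the same $M_s$-cell;
- $t_b=t_{b'}$; and
- $W_b\cap M_s=W_{b'}\cap M_s$.

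By (C1), equivalent edges have the same group.

We claim that each $M_s$-cell $D$ gives at most $\kappa^2$ equivalence classes. A singleton cell is the lower end of at most one tree edge. Any other cell is unmarked, so $M_s\subseteq O[Z]$ for $Z=V\setminus D$. Thus the sets $A_t$ with $t\ge s$ all agree outside $O[Z]$.

Suppose that $v_b,v_{b'}\in D$ and $s\le t_b<t_{b'}$. The edge $b'$ is freed by $A_{t_{b'}}$ but not by $A_{t_b}$. By Lemma 9(a), these two sets have different types on $Z$. So at most $\kappa$ values $t_b\ge s$ occur in $D$. For each value, Lemma 9(b) allows at most $\kappa$ sets $W_b\cap M_s$. This proves the claim.

Let $B_s$ contain one representative of each class. By (C2), $|B_s|\le1380\kappa^2|M_s|$. If a link of price $s$ belongs to a group, then it belongs to $W_b$ for some $b\in B_s$ of that group. Hence
$$\begin{aligned}\sum_{t,D}p(\Gamma(t,D))&\le\sum_s\sum_{b\in B_s}s\cdot|\{\ell\in W_b:p(\ell)=s\}|\\&\le12\sum_s s|B_s|+\sum_{b\in B}p(\text{tail of }W_b).\end{aligned}$$
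Since prices are powers of two, $\sum_s s|M_s|\le2p(O)$. With Lemma 10, the total is at most $(33120\kappa^2+6)\,p(O)\le(C/2)\,p(O)$. ∎

*Proof of Theorem 7.* Call a family of connected $\alpha_0$-thin subsets of $O$ *complete* if every edge of $B$ is freed by one of its members.

Split each group according to the components of the union of its tree paths. If a group frees $b$, then by (F) so does the part whose paths contain $b$. This produces a complete family of no greater total price.

Arbitrary positive prices can be rounded up to powers of two, at the loss of a factor of at most two. So for all positive $p$, some complete family has total price at most $C\,p(O)$. There are only finitely many families, so by continuity this also holds for all $p\ge0$.

The family $\mathcal L$, and hence the notion of completeness, does not depend on $p$. The minimax theorem therefore gives a distribution over complete families in which each link belongs to at most $C$ members in expectation. Let $z_\Gamma$ be the probability that $\Gamma$ is a member. ∎

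## 6. Keeping the paths $Q_u$ covered

**Lemma 12** ([15, 12]). *Let $\mathcal H$ be a finite family of subtrees, with repetitions allowed, that covers all edges of $T$. Let $k\ge1$ be an integer. Then $\mathcal H$ can be partitioned into classes such that:*

*(a) every tree edge lies in at most $2k$ members of each class;*

*(b) the links $u\in U$ for which a single class covers $Q_u$ have total cost at least $(1-1/k)\,c(U)$.*

*Proof.* Any inclusion-minimal cover of $Q_u$ by members of $\mathcal H$ has a unique *top member*, which contains the top edge of $Q_u$. For each $u$, choose a minimal cover whose top member has the lowest possible apex. List its members from bottom to top, and draw an arc labelled $u$ from each member to the next.

Apexes strictly ascend along arcs. If $h$ has an outgoing arc labelled $u$, then the parent edge of its apex belongs to $Q_u$. The paths $Q_u$ are edge-disjoint. So each member has at most one outgoing arc, and members with outgoing arcs have distinct apexes. In particular, the arcs form a forest directed towards its roots.

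Define a level for each label $u$. If the top member for $u$ has no outgoing arc, the level is zero. Otherwise it is one more than the level of that arc's label. Choose a residue modulo $k$ such that the labels with levels in this residue class have total cost at most $c(U)/k$. Delete the arcs with these labels. The components of the remaining forest are our classes, and (b) holds.

Along a directed path, the level drops by one at each change of label. So a remaining directed path has at most $k-1$ labels. As in Lemma 8(d), a given tree edge lies in at most two members of a minimal cover of $Q_u$. To prove (a), it therefore suffices to show that the members of a class containing a tree edge $g$ lie on one directed path.

Let $h_0$ be such a member with lowest apex, and let $h_0,\dots,h_r$ be the directed path to the root of its class. Suppose that a member $h$ of the class contains $g$ and is not on this path. Then $h$ has an outgoing arc. Its apex is an ancestor of the apex of $h_0$ and is strictly below the apex of $h_r$. By distinctness, it lies strictly between the apexes of $h_j$ and $h_{j+1}$ for some $j$. Let $u$ be the label of the arc from $h_j$ to $h_{j+1}$.

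If the apex of $h$ is strictly below the top of $Q_u$, then the outgoing arc of $h$ has label $u$. So $h$ lies between two consecutive members of the cover of $Q_u$, which is impossible.

Otherwise, $h_{j+1}$ is the top member for $u$, and $h$ covers the part of $Q_u$ above the apex of $h_j$. Replace $h_{j+1}$ by $h$ and take a minimal subcover. Its top member is $h$, whose apex is lower than that of $h_{j+1}$. This contradicts the choice of the cover. ∎

## 7. Proof of Theorem 1

Set
$$q=\frac1{144C^2},\qquad\beta=\frac q{18},\qquad k=\frac4\beta,\qquad\theta=\frac\beta{16},\qquad w=24k\alpha_0+28.$$
These are absolute constants, $k$ is an integer, and $2C^2q^2=\beta/4$.

If $c(T)+c(U)\le(2-\beta/4)\mathrm{OPT}$, then (2) already gives ratio $2-\beta/4$. So assume the opposite. By (1), $c(U)\ge(1-\beta/4)\mathrm{OPT}$. Consequently,
$$\begin{aligned}(1-\beta/4)\,c(U)+\beta\,c(T)&=(1-5\beta/4)\,c(U)+\beta\,(c(T)+c(U))\\&\ge(1+\beta/2)\,\mathrm{OPT}.\end{aligned}\tag{5}$$

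Let $a$ be the cost of the tree edges whose originals belong to the optimal solution. Then
$$c(B)\ge c(T)-a,\qquad\operatorname{ch}(O)\le\mathrm{OPT}-8a/9.\tag{6}$$

**Sampling.** Take the weights from Theorem 7, and sample each set $\Gamma$ independently with probability $qz_\Gamma$. Each $b\in B$ is freed by some sampled set with probability at least $1-e^{-q}\ge q/2$. So the expected total reward of the freed edges is at least $\beta\,c(B)$.

For an original $e$ with a copy in $O$, let $m_e$ be the number of sampled sets containing a copy of $e$. If $m_e=0$, add a singleton consisting of one copy of $e$ from $O$. Let $\mathcal H$ be the family of sampled sets and added singletons. Its members are connected and $\alpha_0$-thin, and together they cover $T$.

The variable $m_e$ is a sum of independent indicators and has mean at most $2Cq$. Therefore
$$\mathbb E[\max\{1,m_e\}]\le1+\mathbb E\binom{m_e}2\le1+2C^2q^2=1+\beta/4.$$
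So the expected sum of the charges of the members of $\mathcal H$ is at most $(1+\beta/4)\operatorname{ch}(O)$.

By (6), we can fix an outcome in which the reward of the freed edges, minus this sum of charges, is at least
$$\beta(c(T)-a)-(1+\beta/4)(\mathrm{OPT}-8a/9)\ \ge\ \beta\,c(T)-(1+\beta/4)\,\mathrm{OPT}.\tag{7}$$

**Decomposition.** View each member of $\mathcal H$ as the subtree formed by its paths, and apply Lemma 12. Let $K_1,\dots,K_r$ be the unions of the link sets in the respective classes.

Within a class, at most $2k$ members cover any given tree edge. So each $K_i$ is $2k\alpha_0$-thin, and by Lemma 6 it has width at most $w$. Put
$$\Phi=\rho\Big(\bigcup_iI(K_i)\Big),\qquad\Psi=\sum_i\operatorname{ch}(K_i).$$
Taking unions preserves freed edges and does not increase the total charge. Hence Lemma 12(b), (7) and (5) give
$$\Phi-\Psi\ \ge\ (1-\beta/4)\,c(U)+\beta\,c(T)-(1+\beta/4)\,\mathrm{OPT}\ \ge\ \frac\beta4\,\mathrm{OPT}.$$
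In particular, $\Psi\le\Phi\le c(T)+c(U)\le2\,\mathrm{OPT}$.

**The gain.** When the algorithm stops, every $K_i$ satisfies $\rho(I(K_i)\setminus I)\le(1+\theta)\operatorname{ch}(K_i)$. Summing over $i$ gives
$$\rho(I)\ge\Phi-(1+\theta)\Psi\ge\Big(\frac\beta4-2\theta\Big)\mathrm{OPT}=\frac\beta8\,\mathrm{OPT}.$$
By (1) and (2), the output costs at most $(2-\beta^2/256)\,\mathrm{OPT}$.

Finally, $C=2^{1041}$ and $\beta=1/(2592C^2)>2^{-2094}$. So in both cases the ratio is at most $2-\beta^2/256<2-2^{-4200}$. ∎

## References

1. D. Adjiashvili, F. Hommelsheim, M. Mühlenthaler. Flexible graph connectivity. *Math. Program.* 192 (2022). arXiv:1910.13297.
2. S. Boyd, J. Cheriyan, A. Haddadan, S. Ibrahimpur. A 2-approximation algorithm for flexible graph connectivity. arXiv:2102.03304.
3. J. Cheriyan, T. Jordán, R. Ravi. On 2-coverings and 2-packings of laminar families. ESA 1999.
4. N. Cohen, Z. Nutov. A (1+ln 2)-approximation algorithm for minimum-cost 2-edge-connectivity augmentation of trees with constant radius. *Theoret. Comput. Sci.* (2013).
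5. V. Cohen-Addad, M. Drygala, N. Klein, O. Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582.
6. R. E. Gomory, T. C. Hu. Multi-terminal network flows. *J. SIAM* 9 (1961).
7. F. Grandoni, A. Jabal Ameli, V. Traub. Breaching the 2-approximation barrier for the forest augmentation problem. STOC 2022.
8. F. Hommelsheim, J. Kollenberg. Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph. arXiv:2612.07810.
9. D. Hyatt-Denesik, A. Jabal Ameli, L. Sanità. Improved approximations for flexible network design. ESA 2024. arXiv:2404.08972.
10. K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica* 21 (2001).
11. S. Khuller, U. Vishkin. Biconnectivity approximations and graph carvings. *J. ACM* 41 (1994).
12. R. Ravi, W. Zhang, M. Zlatin. Approximation algorithms for Steiner tree augmentation problems. SODA 2023. arXiv:2207.07983.
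13. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.
14. P. Seymour, R. Thomas. Call routing and the ratcatcher. *Combinatorica* 14 (1994).
15. V. Traub, R. Zenklusen. A better-than-2 approximation for weighted tree augmentation. FOCS 2021. arXiv:2104.07114.
16. V. Traub, R. Zenklusen. A (1.5+ε)-approximation algorithm for weighted connectivity augmentation. STOC 2023. arXiv:2209.07860.
17. A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
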